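\documentclass[12pt,leqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{times}
\swapnumbers

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmm}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Sym}{Sym}

\title[A contracting group with no coarse embedding]{A contracting group with no coarse embedding into Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a finitely generated contracting self-similar group which does not
coarsely embed into Hilbert space. In particular, contracting groups need not
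be amenable, a-T-menable or exact. The group is given by explicit formulas,
and no small cancellation theory is involved. It leads to a finitely presented
simple group which acts properly on $\ell^p$ for all large $p$ and has no
coarse embedding into Hilbert space.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a finite alphabet and let $X^*$ be the rooted tree of words in $X$.
An automorphism $g$ of this tree has a {\it section\/} $g|_v$ at each word $v$,
defined by $g(vw)=g(v)\,g|_v(w)$. A group of automorphisms is
{\it self-similar\/} if it contains the sections of its elements. It is
{\it contracting\/} if, in addition, there is a finite subset which contains,
for each element $g$, the sections of $g$ at all sufficiently long words.
The Grigorchuk group is contracting, as is the iterated monodromy group of any
expanding covering map; see \cite{Nbook}.

Finitely generated contracting groups are residually finite, their word problem
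is solvable in polynomial time \cite{Nbook}, and they have no non-abelian free
subgroups \cite{Nfree}. How close they are to being amenable can be asked in a
strong and in a weak form:
\begin{enumerate}
\item[(a)] Is every such group amenable?
\item[(b)] Does every such group coarsely embed into Hilbert space?
\end{enumerate}
A map $\rho$ from a finitely generated group to a Banach space is a
{\it coarse embedding\/} if it is Lipschitz for the word metric and
$\|\rho(g)-\rho(h)\|\to\infty$ as $d(g,h)\to\infty$. Amenability implies both
a-T-menability and exactness (equivalently, Property A), and each of these
implies the existence of a coarse embedding into Hilbert space \cite{NY,Yu}.

Question (a) is a well-known problem, to which Nekrashevych conjectured a
positive answer (see \cite{BS}). Bartholdi and Vir\'ag proved amenability for
the Basilica group \cite{BV}, and Bartholdi, Kaimanovich and Nekrashevych for
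groups generated by bounded automata \cite{BKN}; further cases are in
\cite{JNS}. Matte Bon, Nekrashevych and Zheng proved it whenever the limit
space has conformal dimension less than two, and also found a contracting group
without the Liouville property \cite{MNZ}.

The classical groups with no coarse embedding into Hilbert space are of a quite
different kind. They go back to Gromov \cite{Gromov,AD}, and are built by small
cancellation from randomly labelled expanders. The examples of Osajda
\cite{Osajda}, Sapir \cite{Sapir}, and Arzhantseva and Tessera \cite{AText}
also rest on this method. We show that even (b) has a negative answer.

\begin{thmA}
There is a finitely generated contracting self-similar group $G$ which does not
coarsely embed into Hilbert space. In particular, $G$ is not exact, not
a-T-menable and not amenable.
\end{thmA}

Contracting groups do admit proper actions on $\ell^p$ for large $p$, and they
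lie in finitely presented groups of Higman--Thompson type. This gives a second
result.

\begin{thmB}
There is a finitely presented simple group which admits a proper affine
isometric action on $\ell^p$, hence a coarse embedding into $\ell^p$, for every
sufficiently large finite $p$, and which does not coarsely embed into Hilbert
space.
\end{thmB}

Johnson and Randrianarivony showed that $\ell^p$ itself does not coarsely embed
into Hilbert space when $p>2$ \cite{JR}. Whether the difference is visible among
groups is a familiar question, of interest because Kasparov and Yu derived the
Novikov conjecture from a coarse embedding into $\ell^p$ \cite{KY}.

Here is the plan of the proof of Theorem A. The group $G$ is generated by two
amenable subgroups. We label the vertices of a deep level of the tree by $1$
and $2$ at random, and allow only the corresponding subgroup to act below each
vertex. This produces almost invariant vectors. Above that level the labels are
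too well mixed to matter, and we prove a Poincar\'e inequality which is uniform
in the depth. The two facts are incompatible with a coarse embedding.

Using a tower of amenable objects that imitate a non-amenable one is the
principle behind box spaces \cite[Ch.~11]{Roe}. Poincar\'e inequalities over a
sparse set of distant pairs were introduced as an obstruction by Tessera
\cite{Tessera}; see also \cite{ATrel}. Passing from a group to its sections one
level at a time is the method by which amenability is proved in
\cite{BV,Kai,BKN}. We use it to reach the opposite conclusion.

\section{The group}

Let $\zeta$ be a primitive sixth root of unity, $O=\Z[\zeta]$ and
$U=\langle\zeta\rangle$. Note that $1-\zeta=\zeta^{-1}$. Put $q=5^6$. For
$1\ne u\in U$ the norm of $1-u$ is $1$, $3$ or $4$, so $U$ acts freely on the
non-zero elements of $O/qO$. We may therefore choose a $U$-invariant set
$D\subset O$ of representatives of $O/qO$ containing $0$. Let
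\[
\Lambda=O^2,\qquad X=D^2\subset\Lambda,\qquad d=\#X=q^4,
\]
and let $e_1,e_2$ be the standard basis of $\Lambda$ over $O$. Words of length
$n$ correspond to elements of $\Lambda/q^n\Lambda$ through
$x_0x_1\cdots\mapsto\sum q^jx_j$. The boundary $X^\omega$ of the tree is thus
the $q$-adic completion of $\Lambda$.

For $k\in\Lambda$ let $t_k$ be the translation by $k$. Let $r_i$ multiply the
$i$-th coordinate by $\zeta$, and put $R=\langle r_1,r_2\rangle$. These are
automorphisms of the tree, and they generate the virtually abelian group
$L=\Lambda\rtimes R$. For a letter $x$ and $r\in R$ we have
\begin{equation}\label{carry}
r|_x=r,\qquad t_k|_x=t_{(x+k-y)/q},
\end{equation}
where $y$ is the letter congruent to $x+k$. So $L$ is self-similar.

An {\it $i$-line\/} in $X$ or in $X^\omega$ is a set obtained by fixing the
coordinate other than the $i$-th. Let $\Sigma\subset X$ be disjoint from the
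$i$-line through $0$. Define $b=b_{i,\Sigma}$ to be the automorphism which fixes
every one-letter word and has the sections
\[
b|_0=b,\qquad b|_x=r_i\ \ (x\in\Sigma),\qquad b|_x=1\ \ (x\notin\Sigma,\ x\neq0).
\]
Let $B_i$ be the finite set of all $b_{i,\Sigma}$. Its elements commute with one
another, preserve every $i$-line in $X^\omega$, and fix the $i$-line through $0$
pointwise. Our groups are
\[
G=\langle L,B_1,B_2\rangle,\qquad H_i=\langle L,B_i\rangle\quad(i=1,2).
\]
Clearly $G$ is finitely generated and self-similar.

We first describe its germs. Let $\Theta=\langle R,B_1,B_2\rangle$. Every
$\theta\in\Theta$ fixes the letter $0$ and satisfies $\theta|_0=\theta$ and
$\theta|_x\in R$ for $x\ne0$, since these conditions pass to products and
inverses. Hence $\Theta$ is finite, and $\theta$ is determined by its germ at
the boundary point $0$. Near any other point, $\theta$ agrees with an element of
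$L$. It follows that $G$ preserves $\Lambda\subset X^\omega$.

Call $z\in X^\omega$ {\it singular\/} for $g$ if there is no neighbourhood of
$z$ on which $g$ agrees with an element of $L$. Induction on word length now
gives, for every $g\in G$:
\begin{equation}\label{germs}
\begin{minipage}{0.85\linewidth}
$g$ has finitely many singular points, all in $\Lambda$, and near any
$z\in\Lambda$ it agrees with $t_{g(z)}\theta t_{-z}$ for a unique
$\theta\in\Theta$.
\end{minipage}
\end{equation}

\begin{prop}\label{prop:contr}
The group $G$ is contracting.
\end{prop}

\begin{proof}
Let $\delta$ be the largest Euclidean norm of a letter, and put
\[
\N=\{\,t_k\theta t_{k'}:\theta\in\Theta,\ |k|,|k'|\le\delta\,\}.
\]
Let $g\in G$. By \eqref{germs} and compactness, there is a level such that on
each of its cylinders $g$ agrees with some $t_k\theta t_{k'}$. By
\eqref{carry}, a section of such an element at a letter has the same form, with
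translation vectors of norm at most $(|k|+2\delta)/q$ and $(|k'|+2\delta)/q$.
Hence all sufficiently deep sections of $g$ lie in $\N$.
\end{proof}

The finite set $\N$ is symmetric, contains $1$, is closed under taking sections
and generates $G$. In other words, it is a finite automaton generating $G$.

\begin{prop}\label{prop:amen}
The groups $H_1$ and $H_2$ are amenable.
\end{prop}

\begin{proof}
The tree automorphisms without singular points form an amenable group
$L_\infty$. Indeed, it is the increasing union over $n$ of the virtually abelian
groups of automorphisms whose sections at level $n$ lie in $L$. The same is true
in one coordinate, with $D$ and $O\rtimes U$ in place of $X$ and $L$. Call the
resulting amenable group $L'_\infty$.

The group $H_i$ permutes the $i$-lines through the amenable group $O\rtimes U$.
So it suffices to show that a finitely generated subgroup $K$ of the kernel of
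this action is amenable. Let $Y$ be a finite union of $i$-lines containing the
singular points of the generators of $K$. Since $K$ preserves $Y$, the singular
points of all its elements lie in $Y$.

Each generator of $H_i$ maps each $i$-line to an $i$-line by an element of
$L'_\infty$. For $b\in B_i$ this holds because $b$ is the identity on the one
line containing its singular point. Thus restriction to $Y$ maps $K$ into a
finite power of $L'_\infty$. Let $K_1$ be the kernel of this map. It fixes $Y$
pointwise, so taking germs as in \eqref{germs} gives a homomorphism from $K_1$
to the locally finite group $\Theta^{Y\cap\Lambda}$. The kernel of this
homomorphism lies in $L_\infty$. Hence $K$ is amenable.
\end{proof}

Next we produce elements of $G$ acting deep in the tree. For a word $v$, let
$t^v_k$ act as $t_k$ below $v$ and trivially elsewhere: $t^v_k(vw)=v\,t_k(w)$.
Observe that
\begin{equation}\label{diag}
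t^v_{qk}=\prod_{y\in X}t^{vy}_k.
\end{equation}
For $b\in B_i$ define conjugates $b^v$ recursively, by a single conjugating
element for all $b$:
\[
b^{\varnothing}=b,\qquad b^{vx}=t^v_x\,b^v\,t^v_{-x}\quad(x\in X).
\]
By induction, $b^v$ fixes $v$ and has section $b$ there. Moreover, $b^{vx}$
agrees with $b^v$ outside the subtree at $v$, fixes each word $vy$, and has
section in $L$ at $vy$ for $y\ne x$. Suppose that $b=b_{i,\Sigma}$ and that the
$i$-th coordinate of $x$ is zero. Then adding $x$ causes no carry in that
coordinate, so the section at $vy$ is $r_i$ if $y-x\in\Sigma$ modulo $q$, and is
trivial for the remaining $y\neq x$.

Split $D$ into two parts, each with at least two elements. A {\it block\/} is a
pair $(i,Z)$, where $Z$ is the set of letters whose coordinate other than the
$i$-th lies in a given one of the parts. There are four blocks, and for each $i$
the two sets $Z$ partition $X$. For each block fix two distinct letters
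$x,x'\notin Z$ whose $i$-th coordinate is zero.

\begin{lem}\label{lem:comm}
Let $(i,Z)$ be a block, $\Sigma\subset Z$ and $k,k'\in Oe_i$. Put
$b=b_{i,\Sigma-x}$ and $\tilde b=b_{i,\Sigma-x'}$, the differences being taken
modulo $q$, and
\[
g=t^v_{qk}\,b^{vx}\,t^v_{-qk},\qquad g'=t^v_{qk'}\,\tilde b^{vx'}\,t^v_{-qk'}.
\]
Then
\[
gg'g^{-1}g'^{-1}=\prod_{y\in\Sigma}t^{vy}_{\zeta^{-2}(k-k')}.
\]
Consequently, all the elements $t^v_k$, $k\in\Lambda$, and $b^v$,
$b\in B_1\cup B_2$, belong to $G$.
\end{lem}

\begin{proof}
The $i$-lines through $x$ and $x'$ miss $Z$, so $b$ and $\tilde b$ are defined.
Outside the subtree at $v$, the elements $g$ and $g'$ agree with $b^v$ and
$\tilde b^v$, which commute. Both fix every $vy$. If $y\notin\Sigma$, at least
one of their sections at $vy$ is trivial. If $y\in\Sigma$, the sections act on
the $i$-th coordinate as
\[
z\mapsto\zeta z+(1-\zeta)k\qquad\text{and}\qquad z\mapsto\zeta z+(1-\zeta)k',
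\]
and their commutator is the translation by
$(1-\zeta)^2(k-k')=\zeta^{-2}(k-k')$. The last assertion follows by induction on
the length of $v$, taking $\Sigma$ to be a single letter.
\end{proof}

\section{Non-embeddability}

A {\it labelled $G$-set of depth $n$\/} is a countable $G$-set $\Omega$ together
with labellings $\tau_\omega:X^n\to\{1,2\}$, for $\omega\in\Omega$, such that
$\tau_{g\omega}(gw)=\tau_\omega(w)$. For a Hilbert space $\K$, the group acts
unitarily on $\ell^2(\Omega;\K)$ by $(gf)(\omega)=f(g^{-1}\omega)$. Let $P_i(w)$
be multiplication by the indicator function of $\{\tau_\omega(w)=i\}$. Then
\[
gP_i(w)g^{-1}=P_i(gw).
\]
A unit vector $f$ is {\it balanced\/} if $\tau_\omega$ is uniformly distributed
on $\{1,2\}^{X^n}$ when $\omega$ has the law $\|f(\omega)\|^2$. The
{\it energy\/} of $f$ is
\[
E(f)=\sum_{i=1}^2\Big(\sum_{u\in U}\|(t_{ue_i}-1)f\|^2
 +\sum_{b\in B_i}\|P_i(0^n)(b-1)f\|^2\Big).
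\]
Thus $B_i$ is tested only where the word $0^n$ has the label $i$. Theorem A
comes from the following two propositions.

\begin{prop}\label{prop:model}
For every $n$ and every $\varepsilon>0$ there are a free labelled $G$-set
$\Omega$ of depth $n$ and a balanced non-negative $\phi\in\ell^2(\Omega)$ with
$E(\phi)\le\varepsilon$.
\end{prop}

\begin{prop}\label{prop:rigid}
There is an $\varepsilon>0$ with the following property. For every $j$ there is
an $n$ such that, for every labelled $G$-set $\Omega$ of depth $n$ and every
balanced $f\in\ell^2(\Omega;\K)$ with $E(f)\le\varepsilon$,
\[
\frac1{d^j}\sum_{v\in X^j}\|(t^v_{e_1}-1)f\|^2\le1.
\]
\end{prop}

The second of these is proved in the next section.

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Self-similarity embeds $G$ in $\widetilde G=G^{X^n}\rtimes\Sym(X^n)$, where the
coordinates multiply by the rule $(g\gamma)|_w=g|_{\gamma(w)}\,\gamma|_w$. Put
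\[
\Omega=\widetilde G\times\{1,2\}^{X^n},\qquad g(\gamma,\sigma)=(g\gamma,\sigma),
\qquad \tau_{(\gamma,\sigma)}(\gamma(w))=\sigma(w).
\]
This is a free labelled $G$-set. Given non-empty finite sets $A_i\subset H_i$,
let
\[
\Omega_\sigma=\{\,(\gamma,\sigma):\gamma|_w\in A_{\sigma(w)}\text{ for all }w\in X^n\,\}.
\]
Let $\phi^2$ be the probability measure obtained by choosing $\sigma$ uniformly
and then a uniform point of $\Omega_\sigma$. The permutation part of $\gamma$ is
independent of $\sigma$, so $\phi$ is balanced.

A translation $t_{ue_i}$ multiplies each $\gamma|_w$ on the left by an element
of $L$. An element $b\in B_i$ multiplies $\gamma|_w$ by $b$ if $\gamma(w)=0^n$,
and by an element of $R$ otherwise. It preserves the set of points where $0^n$
has the label $i$, and on this set $\gamma(w)=0^n$ implies $\sigma(w)=i$. So, in
every move which contributes to the energy, each $\gamma|_w$ is multiplied by
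one of finitely many elements of $H_{\sigma(w)}$. By
Proposition~\ref{prop:amen} we can take the $A_i$ to be F\o lner sets for these
elements. The proportion of $\Omega_\sigma$ which a given move takes out of
$\Omega_\sigma$ is then as small as we wish, and so is $E(\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{prop:contr}, $G$ is contracting. Suppose that $\rho$ is a
coarse embedding of $G$, with its right-invariant word metric, into Hilbert
space. By Schoenberg's theorem, for each $\kappa>0$ there are unit vectors
$\xi_g$ in a Hilbert space $\K$ with
\[
\langle\xi_g,\xi_h\rangle=\exp(-\kappa\|\rho(g)-\rho(h)\|^2).
\]
Take $\varepsilon$ from Proposition~\ref{prop:rigid}, and let $\beta>0$ satisfy
$(12+\#B_1+\#B_2)\beta^2\le\varepsilon/4$. Fix $\kappa$ so small that
$\|\xi_{sg}-\xi_g\|\le\beta$ for all $s\in\N$ and $g\in G$. There is a finite
set $A\subset G$ such that $\langle\xi_{hg},\xi_g\rangle\le1/4$ for all
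$h\notin A$ and $g\in G$. Choose $j$ with $d^j\ge4\,\#A$, take $n$ from
Proposition~\ref{prop:rigid}, and then take $\Omega$ and $\phi$ from
Proposition~\ref{prop:model} with $E(\phi)\le\varepsilon/4$.

Choose a base point $\omega_0$ in each orbit of $\Omega$ and put
$f(g\omega_0)=\phi(g\omega_0)\xi_g$. This vector is balanced. For $s\in\N$, and
$P$ either the identity or one of the $P_i(0^n)$, we have
\[
\|P(s-1)f\|\le\|P(s-1)\phi\|+\beta.
\]
Hence $E(f)\le\varepsilon$. On the other hand, $\langle hf,f\rangle\le1/4$ for
$h\notin A$, so that $\|(h-1)f\|^2\ge3/2$. The elements $t^v_{e_1}$ with
$v\in X^j$ are distinct, so at least three quarters of them lie outside $A$. The
average in Proposition~\ref{prop:rigid} is therefore at least $9/8$, a
contradiction.
\end{proof}

\section{Almost invariant vectors}

We now prove Proposition~\ref{prop:rigid}. Fix a labelled $G$-set $\Omega$ of
depth $n$. For an operator $A$ on $\ell^2(\Omega;\K)$ write $|A|^2=A^*A$ and
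$A[\psi]=\langle A\psi,\psi\rangle$. For a word $v$ of length at most $n$, let
$\bar v\in X^n$ be $v$ followed by zeros, and define
\begin{gather*}
\Delta_{v,i}=\sum_{u\in U}|t^v_{ue_i}-1|^2,\qquad
\Delta_v=\Delta_{v,1}+\Delta_{v,2},\qquad
\Delta'_v=\sum_{i=1}^2\sum_{u\in U}|t^v_{que_i}-1|^2,\\
J_v=\sum_{i=1}^2\sum_{b\in B_i}P_i(\bar v)\,|b^v-1|^2.
\end{gather*}
Since $b^v$ fixes $\bar v$, it commutes with $P_i(\bar v)$. So all these
operators are positive, and $E(f)=(J_\varnothing+\Delta_\varnothing)[f]$. If $k$
is a sum of at most $m$ vectors of the form $ue_i$, the triangle inequality
gives
\begin{equation}\label{triangle}
\|(t^v_k-1)\psi\|^2\le m^2\Delta_v[\psi],\qquad
\|(t^v_{qk}-1)\psi\|^2\le m^2\Delta'_v[\psi].
\end{equation}
In the same way, $\Delta'_v\le q^2\Delta_v$.

Two commutation properties will be used throughout. First, the translations
$t^{vy}_k$, for fixed $v$ and all $y\in X$ and $k\in\Lambda$, commute. By the
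spectral theorem we may treat them as functions of a tuple $(\chi_y)_{y\in X}$
of characters of $\Lambda$, where $t^{vy}_k$ takes the value $\chi_y(k)$. The
operators $\Delta_{vy,i}$ and, by \eqref{diag}, $\Delta'_v$ are such functions.
Second,
\begin{equation}\label{commute}
J_{vx}\text{ commutes with }\Delta_{vy,i}\text{ whenever }y\ne x.
\end{equation}
Indeed, $b^{vx}$ fixes $vy$ and has section in $L$ there, so conjugation by it
permutes the elements $t^{vy}_{ue_i}$, $u\in U$. These elements also fix the
word $\overline{vx}$.

Say that a vector $\psi$ is {\it fair at $v$\/} if the following holds. Whenever
$Q$ is multiplication by the indicator function of an event depending only on
the labels of words beginning with $v$, the number $\|Q\psi\|^2$ is at most the
probability of that event for a uniformly random labelling. A balanced vector is
fair at the empty word.

For the next three lemmas, fix a word $v$ of length $|v|<n$ and a power of two
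$N\le q^{n-|v|-1}$. Put $\gamma(N)=(2+\log_2N)/N$ and
\begin{equation}\label{W}
W=\min\Big(1,\,N^2\sum_{y\in X}\Delta_{vy}\Big),\qquad
W_x=\min\Big(1,\,dN^2\sum_{y\ne x}\Delta_{vy}\Big).
\end{equation}
Then $W_x\le dW$, and $W_x$ commutes with $J_{vx}$ and $\Delta_{vx}$.

When passing from $v$ to $vx$ we shall multiply our vector by $(1-W_x)^{1/2}$.
This discards the part of it which is moved by translations below the other
children of $v$. The first lemma bounds the discarded mass in terms of the
energy which is discarded with it.

\begin{lem}\label{lem:drop}
If $\psi$ is fair at $v$, then
\[
W[\psi]\le2^{22}\Big(\sum_{x\in X}(W_xJ_{vx})[\psi]+N^2\Delta'_v[\psi]+\gamma(N)\Big).
\]
\end{lem}

\begin{proof}
Fix a block $(i,Z)$, with its letters $x,x'$, and let
$S=\sum_{y\in Z}\Delta_{vy,i}$. Partition $(0,\infty)$ into the intervals
\[
I_1=(1,\infty),\qquad I_m=(m^{-2},4m^{-2}]\quad(m=2,4,8,\dots).
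\]
Let $\Pi_m$ be the spectral projection of $S$ for $I_m$, and $\psi_m=\Pi_m\psi$.
For $\Sigma\subset Z$ and $u\in U$ put
\[
T=T_{m,\Sigma,u}=\prod_{y\in\Sigma}t^{vy}_{mue_i}.
\]
We estimate $\|(T-1)\psi_m\|$ from above, and then on average from below.

{\it The upper bound.} For an integer $0\le s<N$, apply Lemma~\ref{lem:comm}
with $k=se_i$ and $k'=k-\zeta^2mue_i$. It gives $T=gg'g^{-1}g'^{-1}$. Consider
the words
\[
w_s=t^v_{qk}(\overline{vx}),\qquad w'_s=t^v_{qk'}(\overline{vx'}).
\]
The element $g$ fixes $w_s$ because $b^{vx}$ fixes $\overline{vx}$, and it fixes
$w'_s$ because its section at $vx'$ is trivial. Likewise $g'$ fixes both words.
So the projection $Q_s=P_i(w_s)P_i(w'_s)$ commutes with $g$ and $g'$, whence
\[
\|Q_s(T-1)\psi_m\|\le2\|Q_s(g-1)\psi_m\|+2\|Q_s(g'-1)\psi_m\|.
\]
Conjugating by $t^v_{qk}$ and using \eqref{triangle}, we obtain
\begin{align*}
\|Q_s(g-1)\psi_m\|&\le\|P_i(\overline{vx})(b^{vx}-1)t^v_{-qk}\psi_m\|\\
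&\le J_{vx}[\psi_m]^{1/2}+2N\Delta'_v[\psi_m]^{1/2}.
\end{align*}
The same holds for $g'$, with $x'$ and $N+m$ in place of $x$ and $N$. Therefore
\begin{equation}\label{Qs}
\|Q_s(T-1)\psi_m\|^2\le432\,A_m[\psi_m],\quad
A_m=J_{vx}+J_{vx'}+\max(N,m)^2\Delta'_v.
\end{equation}

We now remove the projection $Q_s$. Since $N\le q^{n-|v|-1}$, the $2N$ words
$w_s,w'_s$ are distinct. For a uniformly random labelling,
$Q=N^{-1}\sum_sQ_s$ is thus the mean of $N$ independent Bernoulli variables of
parameter $1/4$. By Chebyshev's inequality the event $\{Q<1/8\}$ has probability
at most $12/N$. Let $Q'$ be its indicator, so that $1\le8Q+Q'$. Both $Q$ and
$Q'$ depend only on labels below $vx$ and $vx'$, and so commute with $T$ and
$\Pi_m$. Fairness gives $\|Q'\psi_m\|^2\le\|Q'\psi\|^2\le12/N$. Averaging
\eqref{Qs} over $s$, we find
\begin{equation}\label{upper}
\|(T-1)\psi_m\|^2\le3456\,A_m[\psi_m]+48/N.
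\end{equation}

{\it The lower bound.} Let
\[
\Gamma_m=2^{-\#Z}\sum_{\Sigma\subset Z}\ \sum_{u\in U}|T_{m,\Sigma,u}-1|^2.
\]
We claim that $\Gamma_m\ge1/11$ on the range of $\Pi_m$. Let
$\alpha_{y,u}\in[-\pi,\pi]$ be the argument of $\chi_y(ue_i)$, and put
\[
S_m=\sum_{y\in Z}\sum_{u\in U}4\sin^2(m\alpha_{y,u}/2),
\]
so that $S_1=S$. Using $|\cos t|\le\exp(-\frac12\sin^2t)$ and the subadditivity
of $1-e^{-t}$, we get
\begin{align*}
\Gamma_m&=\sum_{u}\Big(2-2\operatorname{Re}\prod_{y\in Z}\frac{1+\chi_y(ue_i)^m}2\Big)\\
&\ge2\sum_u\Big(1-\prod_{y\in Z}|\cos(m\alpha_{y,u}/2)|\Big)\ge2\,(1-e^{-S_m/8}).
\end{align*}
If $S\in I_1$, then $S_1>1$. If $S\in I_m$ with $m\ge2$, then
$|\alpha_{y,u}|\le\pi\sqrt S/2\le\pi/m$ for all $y$ and $u$. Hence
$S_m\ge(4/\pi^2)m^2S>2/5$. In both cases
$\Gamma_m\ge2(1-e^{-1/20})>1/11$, as claimed.

{\it Summation.} Sum \eqref{upper} over the six values of $u$ and average over
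$\Sigma$. Since $11\cdot6\cdot3456<2^{18}$, the claim yields
\[
\|\psi_m\|^2\le2^{18}\big(A_m[\psi_m]+1/N\big).
\]
Multiply this by $c_m=\min(1,N^2/m^2)$ and sum over $m$. We have
$\sum c_m\le2+\log_2N$ and $c_m\max(N,m)^2=N^2$. The $\Pi_m$ commute with
$\Delta'_v$ and, by \eqref{commute}, with $J_{vx}$ and $J_{vx'}$. So the
operator $M=\sum c_m\Pi_m$ satisfies
\[
M[\psi]\le2^{18}\big((MJ_{vx})[\psi]+(MJ_{vx'})[\psi]+N^2\Delta'_v[\psi]+\gamma(N)\big).
\]
Now $\frac14\min(1,N^2S)\le M\le\min(1,N^2S)$. The second inequality gives
$M\le W_x$, and so $MJ_{vx}\le W_xJ_{vx}$, as the three operators commute;
similarly for $x'$. The first shows that $W$ is at most four times the sum of
the operators $M$ over the four blocks. The lemma follows.
\end{proof}

The second lemma controls the translations which remain. Its left-hand side is a
sum of $d$ terms, while its constants do not depend on $d$.

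\begin{lem}\label{lem:keep}
$\displaystyle\sum_{x\in X}(1-W_x)N^2\Delta_{vx}\le2W+2N^2\Delta'_v$.
\end{lem}

\begin{proof}
This is an inequality between functions of $(\chi_y)$. Where
$N^2\sum_y\Delta_{vy}\le1$, the left-hand side is at most $W$. Elsewhere $W=1$,
and at most one letter $x$ has $W_x<1$, since two would force
$N^2\sum_y\Delta_{vy}<2/d$. For such a letter write
$\chi_x=(\prod_y\chi_y)\prod_{y\ne x}\chi_y^{-1}$. By \eqref{diag} and the
Cauchy--Schwarz inequality,
\[
N^2\Delta_{vx}\le2N^2\Delta'_v+2dN^2\sum_{y\ne x}\Delta_{vy}\le2N^2\Delta'_v+2.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:move}
There is a constant $C\ge1$, depending only on $G$, such that for every letter
$x$ we have $J_{vx}\le(1+1/N)J_v+CN\Delta_v$.
\end{lem}

\begin{proof}
Choose $\lambda$ so that every letter is a sum of at most $\lambda$ vectors
$ue_i$. Since $t^v_x$ takes $\bar v$ to $\overline{vx}$, for $b\in B_i$ we have
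\begin{align*}
\|P_i(\overline{vx})(b^{vx}-1)\psi\|&=\|P_i(\bar v)(b^v-1)t^v_{-x}\psi\|\\
&\le\|P_i(\bar v)(b^v-1)\psi\|+2\lambda\Delta_v[\psi]^{1/2}.
\end{align*}
Square this, use $(s+t)^2\le(1+1/N)s^2+2Nt^2$, and sum over $i$ and $b$. We may
take $C=8\lambda^2(\#B_1+\#B_2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Put $\eta=1/(9\cdot2^{22})$ and $c=\eta/d^2$. Our choice of $q$ ensures that
\begin{equation}\label{gain}
2q^2/d=2/q^2\le\eta/2.
\end{equation}
Let $N_l=2^lN_0$, where $N_0$ is a power of two so large that
\[
N_0\ge2C/\eta\qquad\text{and}\qquad\sum_{l\ge0}\gamma(N_l)\le c/32.
\]
Set $\varepsilon=c/(32\eta N_0^2)$. Given $j$, choose $n$ with $q^{n-j}\ge N_j$,
and let $f$ be balanced with $E(f)\le\varepsilon$.

Define vectors $f_v$ for $|v|\le j$ by
\[
f_\varnothing=f,\qquad f_{vx}=(1-W_x)^{1/2}f_v,
\]
where $W_x$ is formed at $v$ as in \eqref{W}, with $N=N_{|v|}$. Since $W_x$
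commutes with the label projections below $vx$, each $f_v$ is fair at $v$. Put
\[
\Phi_v=J_v+\eta N_{|v|}^2\Delta_v,\qquad
\Psi_v=\Phi_v[f_v]+c\,(1-\|f_v\|^2).
\]
We claim that for $|v|<j$, with $N=N_{|v|}$,
\begin{equation}\label{step}
\frac1d\sum_{x\in X}\Psi_{vx}\le(1+1/N)\Psi_v+\gamma(N).
\end{equation}
As $W_x$ commutes with $\Phi_{vx}$, the left-hand side equals
$c(1-\|f_v\|^2)+A[f_v]$, where
\[
A=\frac1d\sum_x\Big(J_{vx}-W_xJ_{vx}+4\eta(1-W_x)N^2\Delta_{vx}+cW_x\Big).
\]
By Lemma~\ref{lem:keep} and the inequality $W_x\le dW$,
\[
A\le\frac1d\Big(\sum_xJ_{vx}-\sum_xW_xJ_{vx}+9\eta W+8\eta N^2\Delta'_v\Big).
\]
Evaluate at $f_v$ and apply Lemma~\ref{lem:drop} to the term $9\eta W$. The sums
$\sum_xW_xJ_{vx}$ cancel, leaving
\[
A[f_v]\le\frac1d\sum_xJ_{vx}[f_v]+\frac2dN^2\Delta'_v[f_v]+\gamma(N).
\]
Lemma~\ref{lem:move} and the inequality $\Delta'_v\le q^2\Delta_v$ then give
\[
A[f_v]\le(1+1/N)J_v[f_v]+\big(CN+2q^2N^2/d\big)\Delta_v[f_v]+\gamma(N).
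\]
By \eqref{gain} and the choice of $N_0$, the coefficient of $\Delta_v[f_v]$ is
at most $\eta N^2$. This proves \eqref{step}.

We have $\Psi_\varnothing\le\eta N_0^2E(f)\le c/32$ and
$\prod_l(1+1/N_l)\le2$. Iterating \eqref{step}, we obtain
\begin{equation}\label{total}
\frac1{d^j}\sum_{v\in X^j}\Psi_v\le2\Big(\frac c{32}+\frac c{32}\Big)=\frac c8.
\end{equation}
Finally, $f_v=K_vf$, where $K_v$ is a product of positive contractions. They are
functions of translations supported on disjoint subtrees, so they commute, and
$0\le K_v\le1$. Thus $(1-K_v)^2\le1-K_v^2$, that is,
$\|f-f_v\|^2\le1-\|f_v\|^2$. Hence
\[
\|(t^v_{e_1}-1)f\|^2\le2\Delta_v[f_v]+8\,(1-\|f_v\|^2)\le8\Psi_v/c,
\]
and \eqref{total} completes the proof.
\end{proof}

\section{Proper actions}

Let $\V$ be the group of homeomorphisms $h$ of $X^\omega$ with the following
property: for every sufficiently long word $v$ there are a word $u$ and an
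element $g\in G$ such that $h(vw)=u\,g(w)$ for all $w\in X^\omega$. This is the
R\"over--Nekrashevych group of $G$, and it contains $G$. We quote the following
from \cite[Sections 4 and 5]{Nfp}.

\begin{thmm}[Nekrashevych]
For any self-similar group $G$, the commutator subgroup $\V'$ is simple, and
$\V/\V'$ is a quotient of $\Z/2\oplus G/G'$. If $G$ is contracting, then $\V$ is
finitely presented. \qed
\end{thmm}

For $k\in Oe_i$ we have $t_kr_it_{-k}r_i^{-1}=t_{(1-\zeta)k}$. So our group $G$
is generated by finitely many elements of finite order, and $G/G'$ is finite.
Hence $\V'$ has finite index in $\V$, and is a finitely presented simple group.
It contains a subgroup of finite index in $G$, so by Theorem A it does not
coarsely embed into Hilbert space.

The remaining assertion of Theorem B is contained in the next proposition. Its
proof applies to any contracting group, and we claim no originality for the
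method: it combines Farley's cocycle for Thompson's groups \cite{Farley} with
the use of H\"older functions to construct $\ell^p$-cocycles on hyperbolic
spaces \cite{BP}.

\begin{prop}\label{prop:lp}
For all sufficiently large finite $p$, the group $\V$ has a proper affine
isometric action on $\ell^p$.
\end{prop}

\begin{proof}
Identify a pair $(v,g)\in Y=X^*\times G$ with the map $w\mapsto v\,g(w)$ of
$X^\omega$ into itself. The group $\V$ acts by composition on the countable set
of maps $\widehat Y=\V\circ Y$. For $y=(v,g)$, let $y_m$ be the pair obtained by
keeping the last $m$ letters of $v$, after padding $v$ on the left with zeros if
necessary.

Choose $k\ge1$ such that the sections at level $k$ of all elements of $\N^3$ lie
in $\N$. Define symmetric reflexive relations on $Y$ by $\mathcal R_0=Y\times Y$
and
\[
\mathcal R_l=\{\,(y,y'):y'_{lk}\in\N\circ y_{lk}\,\}\qquad(l\ge1).
\]
By the choice of $k$, the threefold composition of $\mathcal R_{l+1}$ is
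contained in $\mathcal R_l$. For such a sequence of relations, the metrization
lemma \cite[Ch.~6, Lemma 12]{Kelley} provides a pseudo-metric $\varrho$ on $Y$
with
\[
\mathcal R_l\subset\{\varrho<2^{-l}\}\subset\mathcal R_{l-1}\qquad(l\ge1).
\]
Define $F$ on $\widehat Y$ to be zero outside $Y$, and on $Y$ by
\[
F(y)=\max\big(0,\,1-4\varrho(y,X^*\times\{1\})\big).
\]
Then $F=1$ on $X^*\times\{1\}$. If $F(v,g)>0$, then $(v,g)$ is
$\mathcal R_1$-related to some $(v',1)$, so $g$ is a section of an element of
$\N$. Thus $F$ is supported in $X^*\times\N$.

Let $h\in\V$. Since $G$ is contracting, there is an $m$ such that
$h\circ(v,1)\in X^*\times\N$ for all $v\in X^m$. If $y=(v,g)$ and $|v|\ge m+lk$,
it follows that $(y,h\circ y)\in\mathcal R_l$, and so
$|F(h\circ y)-F(y)|\le4\cdot2^{-l}$. The support of $F$ has at most $d^s\,\#\N$
points with $|v|=s$. Therefore $|F(h\circ y)-F(y)|^p$ is summable over the
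support of $F$ as soon as $2^{p/k}>d$. Applying this to $h^{-1}$ as well, we see
that
\[
h\longmapsto hF-F
\]
is a cocycle with values in $\ell^p(\widehat Y)$.

It remains to check that this cocycle is proper. Suppose that
$\|hF-F\|_p^p<m$, with $m$ an integer. Call a word $v$ {\it bad\/} if
$h\circ(v,1)\notin X^*\times\N$. Each bad word contributes $1$ to
$\|hF-F\|_p^p$. Prefixes of bad words are bad, because $\N$ is closed under
taking sections. So no word of length $m$ is bad. Thus $h$ is determined by
$d^m$ pairs $(u,g)\in X^*\times\N$ whose cylinders $uX^\omega$ partition
$X^\omega$. There are finitely many partitions into $d^m$ cylinders, and hence
finitely many such $h$.
\end{proof}

Two comments are in order. First, we have made no attempt to keep the alphabet
small. The estimate closes because of \eqref{gain}: passing to the next level
multiplies distances by $q$, which costs a factor $q^2$ in the energy, and this
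cost is shared among $d=q^4$ children. So the argument needs a lattice of rank
greater than two, in keeping with the threshold in the amenability theorem of
\cite{MNZ}. It says nothing about iterated monodromy groups of rational maps of
the sphere.

Second, Proposition~\ref{prop:rigid} relies on orthogonality and on the spectral
theorem. We do not know the infimum of the exponents $p>2$ for which $G$
coarsely embeds into $\ell^p$.

\end{document}
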